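\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\PO}{\mathrm{P}\Omega}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\ID}{\mathrm{Inndiag}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\cod}{\mathrm{cod}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bZ}{\mathbf{Z}}
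\newcommand{\bC}{\mathbf{C}}
\newcommand{\Al}{\mathsf{A}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Recognizing simple groups by degrees and codegrees]
{Recognizing the finite simple groups by their character degrees and codegrees}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $H$ be a simple classical group of rank at least $3$, other than
$\PSL_4(2)$ and $\PSU_4(2)$. We show that if every character degree
of a nonsolvable finite group $G$ is a character degree of $H$, then
$G/\bZ(G)$ lies between $H$ and its group of inner-diagonal
automorphisms, and that $G\cong H$ if $G$ is perfect. We use this to
decide Huppert's conjecture for every nonabelian simple group and to
list all of its counterexamples. We also complete the proof of the
codegree conjecture: every nonabelian simple group is determined,
among all finite groups, by its set of character codegrees.
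\end{abstract}

\maketitle

\section{Introduction}

For a finite group $G$, let $\cd(G)$ be the set of degrees of its
irreducible complex characters. We write $b(G)$ for the largest
member of $\cd(G)$ and, if $G$ is nonabelian, $c(G)$ for the smallest
member other than $1$. Cossey and Nguyen~\cite{CN} proved that the
ratio $b(G)/c(G)$ bounds the orders and multiplicities of the
nonabelian composition factors of $G$ other than the groups
$\PSL_2(q)$. The sharpest question of this kind asks whether the
degrees identify a simple group exactly. Huppert~\cite{Hu}
conjectured that if $H$ is nonabelian simple and $\cd(G)=\cd(H)$,
then $G$ is the direct product of $H$ and an abelian group.

Huppert's conjecture is known for the alternating groups~\cite{BTZ},
the sporadic groups, the exceptional groups of Lie type, and the
classical groups of rank at most $2$; see~\cite{TV2,NTW} and the
references there, which for some small groups are preprints of
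Huppert. For classical groups of higher rank it is known in a few
families of small dimension, such as $\PSL_4(q)$ with
$q\geq13$~\cite{NTW}. Tong-Viet~\cite{TV1} proved the weaker
statement in which the multiplicities of the degrees are also given.
Very recently Wang and Zheng found an almost simple counterexample;
we rely on the account of their work in~\cite{BY}.

Our first result concerns the remaining groups, and it needs only one
of the two inclusions in Huppert's hypothesis. As usual $\PSL^+=\PSL$
and $\PSL^-=\PSU$. Let $\mathcal C$ consist of the groups
\[
\begin{gathered}
\PSL_n^\eps(q)\ \ (n\geq4,\ (n,q)\neq(4,2)),\qquad \PSp_{2n}(q)\ \ (n\geq3),\\
\Omega_{2n+1}(q)\ \ (n\geq3,\ q\text{ odd}),\qquad \PO^\eps_{2n}(q)\ \ (n\geq4).
\end{gathered}
\]
The omitted groups $\PSL_4(2)\cong\Al_8$ and
$\PSU_4(2)\cong\PSp_4(3)$ are among the known cases. We write
$\ID(H)$ for the group of inner-diagonal automorphisms of $H$.

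\begin{theoremA}
Let $H\in\mathcal C$ and let $G$ be a nonsolvable finite group with
$\cd(G)\subseteq\cd(H)$. Then, up to isomorphism,
$H\leq G/\bZ(G)\leq\ID(H)$. If $G/\bZ(G)\cong H$, then
$G\cong H\times\bZ(G)$. In particular, $H$ is the only nontrivial
perfect group all of whose character degrees lie in $\cd(H)$.
\end{theoremA}

Once the diagonal automorphisms have been analyzed, Theorem~A and the
known cases give a complete answer to Huppert's question.

\begin{theoremB}
Let $H$ be any nonabelian finite simple group and $G$ a finite group.
Then $\cd(G)=\cd(H)$ if and only if one of the following holds.
\begin{enumerate}
\item[(i)] $G\cong H\times A$ with $A$ abelian.
\item[(ii)] $H=\PSL_n^\eps(q)$, where $q\geq5$ and $n=q-\eps$ is a
power of $2$; moreover $G'\cong H$, and $G/\bZ(G)$ is isomorphic to
the subgroup $H.2$ of $\PGL_n^\eps(q)$.
\end{enumerate}
\end{theoremB}

So the conjecture fails for $\PSL_8(9)$, for $\PSL_{q-1}(q)$ with
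$q\geq5$ a Fermat prime, and for $\PSU_{q+1}(q)$ with $q\geq7$ a
Mersenne prime. It holds for every other nonabelian simple group.

The \emph{codegree} of $\chi\in\Irr(G)$ is $|G:\ker\chi|/\chi(1)$,
and $\cod(G)$ is the set of codegrees. The codegree version of
Huppert's conjecture is Problem~20.79 of the Kourovka Notebook. Hung
and Moret\'o~\cite{HM1,HM2} reduced it to a question on extensions of
$H$. It is known for the alternating, sporadic, exceptional and
linear groups and for $\PSU_3(q)$; see~\cite{HM2,TV3} and the
references there. We treat the other classical groups, and find that
this version has no exceptions.

\begin{theoremC}
Let $H$ be any nonabelian finite simple group and $G$ a finite group.
If $\cod(G)=\cod(H)$, then $G\cong H$.
\end{theoremC}

The outline of the proofs of Theorems~A and~B goes back
to~\cite{Hu}. Its hardest step is to exclude a noncentral abelian
normal subgroup. For groups of Lie type this has been done by going
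through the maximal subgroups of $H$, which is not feasible in large
rank. We show instead that such a normal subgroup always produces a
degree larger than $b(H)$, whether or not the extension splits
(Theorem~\ref{thm:abelian}). The proofs use the classification of
finite simple groups, and published tables for a few small groups.

In Section~\ref{sec:A} we state four results on the groups in
$\mathcal C$ and deduce Theorem~A from them. Theorem~B is proved in
Section~\ref{sec:B}. The four results are established in
Sections~\ref{sec:degrees}--\ref{sec:diag}, and Theorem~C in
Section~\ref{sec:C}. The last section shows that the groups in
Theorem~B(ii) have the stated degrees.

\section{Groups whose degrees are degrees of a classical group - Theorem~A}\label{sec:A}

Unless we say otherwise, $H\in\mathcal C$, $q=p^f$ with $p$ prime,
and $D=\cd(H)$. Let $L$ be the group of simply connected type with
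$L/\bZ(L)=H$, and put $d=|\bZ(L)|=|\ID(H):H|$. Let $r$ and $h$ be the
rank and the Coxeter number of the underlying algebraic group, and
put $N=rh/2$. The Steinberg character $\St$ has degree $q^N=|H|_p$
and extends to $\Aut(H)$. By~\cite{MZ} and Lemma~\ref{lem:ppart}
below,
\begin{equation}\label{eq:St}
\text{$q^N$ is the only nontrivial power of $p$ in $D$, and the only multiple of $q^N$ in $D$.}
\end{equation}
We postpone the proofs of the next four results.

\begin{theorem}\label{thm:socle}
Suppose that $X$ has a unique minimal normal subgroup, that this
subgroup is nonabelian, and that $\cd(X)\subseteq D$. Then
$H\leq X\leq\ID(H)$.
\end{theorem}

\begin{theorem}\label{thm:abelian}
Let $V$ be a noncentral abelian normal subgroup of a finite group $X$
with $X/V\cong H$. Then $b(X)>b(H)$. If $V$ is a $p$-group, then
$b(X)^2\geq|H|$.
\end{theorem}

\begin{proposition}\label{prop:degrees}
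\textup{(a)} If $d>1$, there is an integer $u$ such that $L$ has an
irreducible character of degree $u$ over each linear character of
$\bZ(L)$, and $ju\notin D$ whenever $j>1$ divides a power of $d$.

\textup{(b)} For each $p'$-number $v>1$ in $D$ there is a $p'$-number
$u\in D$ such that no $p'$-number in $D$ is a multiple of both $u$
and $v$.
\end{proposition}

\begin{theorem}\label{thm:diag}
Suppose that $G'$ is a quotient of $L$, that
$H\leq G/\bZ(G)\leq\ID(H)$, and that $\cd(G)\subseteq D$.

\textup{(a)} If $G/\bZ(G)=H$, then $G'\cong H$.

\textup{(b)} If $G/\bZ(G)\neq H$ and $\cd(G)=D$, then $G$ and $H$ are
as in Theorem~B\textup{(ii)}.
\end{theorem}

\begin{proof}[Proof of Theorem~A]
Choose $M\unlhd G$ maximal such that $G/M$ is nonsolvable. By
Theorem~\ref{thm:socle} we have $H\leq G/M\leq\ID(H)$. Then
$b(G/M)\geq b(H)\geq b(G)$, so $M$ lies in the kernel of a character
of largest degree. By a theorem of Broline and
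Garrison~\cite[Corollary~12.20]{Is}, $M$ is nilpotent.

Let $E$ be the last term of the derived series of $G$, so that
$EM/M=H$. Theorem~\ref{thm:abelian}, applied to $EM/M'$, shows that
$E$ centralizes $M/M'$. Hence $E$ centralizes all lower central
factors of $M$. Being perfect, it centralizes $M$. Thus $E$ is
quasisimple with $\bZ(E)=E\cap M$. The character $\St$ of $E$ extends
to $G$, so Gallagher's theorem and~\eqref{eq:St} show that $G/E$ is
abelian. Therefore $E=G'$ and $[G,M]\leq\bZ(E)$. If $\phi\in\Irr(E)$
and $\theta\in\Irr(M)$ lie over the same character of $\bZ(E)$, they
define an irreducible character $\phi\theta$ of $EM$. The irreducible
characters of $G$ above it have degree $\phi(1)\theta(1)j'$ with
$j'\mid d$.

Suppose that $\bZ(E)$ has a character $\zeta$ of order $p$. Then $H$
is $\Sp_6(2)$, $\Omega_8^+(2)$, $\Omega_7(3)$, $\PSU_4(3)$ or
$\PSU_6(2)$. By~\cite{Atlas}, $E$ has a character of degree $q^N$
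over $\zeta$, so every $\theta$ over $\zeta$ is linear
by~\eqref{eq:St}. But $E$ also has a character over $\zeta$ of degree
\begin{equation}\label{eq:covers}
8,\qquad 8,\qquad 27,\qquad 15\text{ or }36,\qquad 56
\end{equation}
respectively, and no product of this degree with a divisor of $d$
lies in $D$. So $p\nmid|\bZ(E)|$, and $E$ is a quotient of $L$.

We claim that $M=\bZ(G)$. This is clear if $d=1$. Otherwise, given
$\theta\in\Irr(M)$, choose $\phi$ of degree $u$ as in
Proposition~\ref{prop:degrees}(a). Since $M$ is nilpotent and $|M'|$
divides $d$, the degree $\theta(1)$ divides a power of $d$. Hence
$\theta(1)j'=1$, so $\theta$ is linear and $G$-invariant. This proves
the claim, and Theorem~\ref{thm:diag}(a) gives the remaining
assertions.
\end{proof}

\section{Huppert's conjecture - Theorem~B}\label{sec:B}

\begin{lemma}\label{lem:nonsolvable}
If $\cd(G)=D$, then $G$ is not solvable.
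\end{lemma}

\begin{proof}
Suppose that $G$ is solvable, and let $G/K$ be a minimal nonabelian
quotient. By~\cite[Lemma~12.3]{Is}, $G/K$ is an $\ell$-group for a
prime $\ell$, or a Frobenius group.

In the first case take a nonlinear $\tau\in\Irr(G/K)$. By Gallagher's
theorem, $v\tau(1)\in D$ for every $v\in D$ prime to $\ell$. If
$\ell\neq p$ we take $v=q^N$. If $\ell=p$, then $\tau(1)=q^N$ and we
take any such $v>1$. Both choices contradict~\eqref{eq:St}.

In the second case let the Frobenius kernel have order $\ell^a$ and
index $v$, so that $v\in D$ and $v<\ell^a$.
By~\cite[Theorem~12.4]{Is}, for each $u\in D$ either
$\ell^a\mid u^2$, or $D$ contains a common multiple of $u$ and $v$
that divides $uv$. If $\ell=p$, this contradicts
Proposition~\ref{prop:degrees}(b). If $\ell\neq p$, the choice
$u=q^N$ gives $v=q^N$. Then $\ell^a\mid u^2$ for all
$u\in D\setminus\{1,q^N\}$. But the smallest degree $u$ of a
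nontrivial unipotent character satisfies $u_{p'}^2<q^N<\ell^a$;
see~\cite[\S13.8]{Ca}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Suppose that $\cd(G)=\cd(H)$. By the results quoted in the
introduction we may assume that $H\in\mathcal C$. Then
Lemma~\ref{lem:nonsolvable}, Theorem~A and Theorem~\ref{thm:diag}(b)
give (i) or (ii). The converse is clear for (i), and for (ii) it is
proved in Section~\ref{sec:examples}.
\end{proof}

\section{Character degrees of the classical groups}\label{sec:degrees}

We refer to~\cite{Ca,GM} for Lusztig's theory. Let $L^*$ be the dual
group of $L$, let $H^*=[L^*,L^*]$, and put $P=|L|_{p'}$. For a
semisimple $s\in L^*$, let $C(s)$ be the group of rational points of
its connected centralizer, and put
\[
\gamma(s)=|C(s)|_{p'},\qquad e(s)=|\bC_{L^*}(s):C(s)|.
\]
Then $e(s)$ divides $d$. A character in the Lusztig series of $s$ has
degree $P\psi(1)/(e'\gamma(s))$, where $\psi$ is a unipotent
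character of $C(s)$, and $e'\mid e(s)$ is the length of the orbit of
the character under diagonal automorphisms. Its central character
corresponds to $sH^*$ under an isomorphism
$\Irr(\bZ(L))\cong L^*/H^*$. In particular, the characters of $H$ are
those with $s\in H^*$.

The series contains $e(s)$ \emph{semisimple} characters. They have
degree $P/(e(s)\gamma(s))$ and form a single orbit. These are the
only characters of $p'$-degree unless $H=\Sp_{2n}(2)$. In that case a
factor $\Sp_{2a}(2)$ of $C(s)$ with $a\geq2$ has four more unipotent
characters of odd degree, namely
$(2^a+\delta)(2^{a-1}+\delta')/(2+\delta\delta')$ with
$\delta,\delta'=\pm1$; see~\cite{Ma1}.

We represent $s$ by a matrix in the general linear, unitary or
conformal group. Up to isogeny, and modulo scalars in type $A$, the
group $C(s)$ is a product of \emph{factors} attached to the
eigenvalues. These are groups $\GL_m^\pm(q^k)$ and, outside type $A$,
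either at most two symplectic or orthogonal groups over $\FF_q$ (if
the multiplier of $s$ is a square) or at most one over $\FF_{q^2}$
(if it is not). The rank of a factor always means its absolute rank;
for instance, $\GL_m^\pm(q^k)$ has rank $mk$. We write $\Phi_i$ for
the $i$th cyclotomic polynomial.

\begin{lemma}\label{lem:ppart}
Put $g=2n-2$ if $H=\Omega_{2n+1}(q)$, $g=n$ if $H=\PSp_{2n}(q)$ with
$q$ odd, and $g=h-1$ otherwise. Let $q^N\neq v\in D$. Then
$v_p\leq q^{N-g}$. In type $A$, $v_p$ is a power of $q$. If
$H=\PSp_{2n}(q)$ with $q$ odd and $v_p>q^{N-2n+1}$, then
$v=q^{N-n}(q^n\pm1)/2$.
\end{lemma}

\begin{proof}
By~\cite[\S13.8]{Ca}, a unipotent degree other than $q^N$ has
$p$-part at most $q^{N-h+1}$, and in type $A$ the $p$-parts of
unipotent degrees are powers of $q$. If $s\neq1$, then $C(s)$ has at
most $N-g$ positive roots. When $L^*$ has type $B_n$, it has at most
$N-2n+1$ unless it has type $D_n$. For a centralizer of type $D_n$ we
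apply the first sentence to $C(s)$.
\end{proof}

The values of $c(H)$ are given in~\cite{TZ}. Every $H\in\mathcal C$
with $c(H)\leq36$ appears in Table~\ref{tab:small}. There $m_0$ is a
lower bound for the dimension of a nontrivial absolutely irreducible
$H$-module in characteristic other than $p$, and $k_0$ is an upper
bound for the class number $k(H)$; see~\cite{Atlas,HiM,FG}.

\begin{table}[ht]
\caption{Some small groups.}\label{tab:small}
\small
\begin{tabular}{llrr|llrr}
\hline
$H$ & degrees in $[2,36]$ & $m_0$ & $k_0$ & $H$ & degrees in $[2,36]$ & $m_0$ & $k_0$\\ \hline
$\PSL_4(3)$ & 26 & 26 & 29 & $\PSp_6(3)$ & 13 & 13 & 74\\
$\PSL_5(2)$ & 30 & 29 & 27 & $\Sp_8(2)$ & 35 & 35 & 81\\
$\PSU_4(3)$ & 21, 35 & 20 & 20 & $\PSp_8(3)$ & none & 40 & 891\\
$\PSU_5(2)$ & 10, 11 & 10 & 47 & $\Omega_7(3)$ & none & 77 & 58\\
$\PSU_6(2)$ & 22 & 21 & 46 & $\Omega_8^+(2)$ & 28, 35 & 28 & 53\\
$\PSU_7(2)$ & none & 42 & 529 & $\Omega_8^-(2)$ & 34 & 33 & 39\\
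$\Sp_6(2)$ & 7, 15, 21, 27, 35 & 7 & 30 & & & &\\ \hline
\end{tabular}
\end{table}

Call $H$ \emph{generic} if it is not $\Sp_6(2)$, $\Sp_8(2)$ or
$\Omega_8^+(2)$. For generic $H$ we use the maximal tori of $L^*$ in
Table~\ref{tab:tori}, together with Zsigmondy primes $\ell_j$
dividing $|T_j|$. The last column gives the orders of $q$ (of
$\eps q$ in type $A$) modulo $\ell_1$ and $\ell_2$.

\begin{table}[ht]
\caption{Maximal tori.}\label{tab:tori}
\small
\begin{tabular}{lllll}
\hline
Type & $n$ & $|T_1|$ & $|T_2|$ & Orders\\ \hline
$A^\eps_{n-1}$ & odd & $(q^n-\eps)/(q-\eps)$ & $q^{n-1}-1$ & $n,\ n-1$\\
$A^\eps_{n-1}$ & even & $q^{n-1}-\eps$ & $(q^n-1)/(q-\eps)$ & $n-1,\ n$\\
$B_n,C_n$ & odd & $q^n+1$ & $q^n-1$ & $2n,\ n$\\
$B_n,C_n,D_n^-$ & even & $q^n+1$ & $(q^{n-1}-1)(q+1)$ & $2n,\ n-1$\\
$D_n^-$ & odd & $q^n+1$ & $(q^{n-1}+1)(q-1)$ & $2n,\ 2n-2$\\
$D_n^+$ & odd & $(q^{n-1}+1)(q+1)$ & $q^n-1$ & $2n-2,\ n$\\
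$D_n^+$ & even & $(q^{n-1}+1)(q+1)$ & $(q^{n-1}-1)(q-1)$ & $2n-2,\ n-1$\\ \hline
\end{tabular}
\end{table}

For $\PSL_6(2)$ and $\PSL_7(2)$ we instead take $T_2$ of order $45$
and $93$, with $\ell_2=5$ and $31$. For $\Sp_{2n}(2)$ with $n$ even
we add a torus $T_3$ of order $3(2^{n-1}+1)$ and a prime $\ell_3$
modulo which $2$ has order $2n-2$. We choose $\ell_1$ so that the
order of $p$ modulo $\ell_1$ is $f$ times that of $q$. This is
possible except for $\PSL_4(4)$, where $\ell_1=7$. Thus
$\ell_1\nmid|\Out(H)|$.

An element of $T_1$ of order $\ell_1$ has centralizer $T_1$ in $L^*$.
More generally, each $T_j$ is the centralizer of an element of $H^*$.
An element of order $\ell_j$ will do, except for the tori with two
cyclic factors in types $A$, $B$ and $C$, where we take a generator
in each factor. So $P/|T_j|\in D$.

\begin{lemma}\label{lem:tori}
Let $H$ be generic and $u=P/|T_1|$.

\textup{(a)} The $\ell_j$-part of a member of $D$ is $1$ or
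$|H|_{\ell_j}$.

\textup{(b)} Every $p'$-number $v>1$ in $D$ is divisible by some
$\ell_j$.

\textup{(c)} If $j>1$ divides a power of $|\Out(H)|$, then
$ju\notin D$.
\end{lemma}

\begin{proof}
(a) The prime $\ell_j$ does not divide $2d$. It divides just one
cyclotomic factor of the order polynomial of $L$, and that factor has
multiplicity one.

If a character in the series of $s$ has degree prime to $\ell_1$,
then $s$ centralizes an element of order $\ell_1$, so we may take
$s\in T_1$. If $s\neq1$, then $C(s)$ has a single factor, apart from
a possible torus of rank one. In type $A$ this factor is
$\GL_m^\eps(q^k)$, where $mk$ is the odd member of $\{n-1,n\}$.
Otherwise it is $\GU_m(q^k)$, $\Sp_{2a}(q^2)$, $\SO^-_{2a}(q^2)$ or
$\SO^-_{2a}(q)$.

(b) By inspection of these factors, $\ell_2\nmid\gamma(s)$ for
$1\neq s\in T_1$, unless $L^*=\SO_{2n+1}(q)$ with $q$ odd and $n$
even, and $C(s)=\SO_{2n}^-(q)$. In that case $s$ has nontrivial
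spinor norm, because $q^n\equiv1\pmod 4$, so $s\notin H^*$. If $s=1$,
then $H=\Sp_{2n}(2)$ and $v$ is one of the four degrees listed above.
Each of them is divisible by some $\ell_j$.

(c) Suppose that a character in the series of $s$ has degree $ju$. We
may take $s\in T_1$. Every unipotent degree of $C(s)$ is at most
$|C(s)|_p$ by~\cite{LMT}, so $j\leq|T_1||C(s)|_p/\gamma(s)$. Since
\[
\prod_{i\geq1}(1-2^{-i})>0.28,\qquad \prod_{i\geq1}(1-3^{-i})>0.56,\qquad \prod_{i\geq1}(1-4^{-i})>0.68,
\]
the order formulas show that this bound is less than $2$, with two
exceptions: $H=\PSL_n(2)$, and $H=\Omega_{2n}^+(2)$ with $s=1$. There
it is less than $4$ and $|\Out(H)|=2$, so $j=2$. In the linear case
this also forces $s=1$, since otherwise the $2$-part of the degree is
a power of $2^k$ with $k\geq3$. In both groups the only unipotent
degree with $2$-part $2$ belongs to the reflection character of the
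Weyl group~\cite[\S13.8]{Ca}. That degree is less than $2^h$, and
$2^h<2u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degrees}]
(a) As $d>1$, the group $H$ is generic. Since $L^*=T_1H^*$, each
coset of $H^*$ contains an element of $T_1$ of order divisible by
$\ell_1$. Its centralizer is $T_1$, so it yields a character of
degree $u=P/|T_1|$. Now use Lemma~\ref{lem:tori}(c).

(b) If $H$ is not generic, then by~\cite{Atlas} no member of
$D\setminus\{1\}$ divides all odd degrees larger than $b(H)/3$, and
we take $u$ among these.

Let $H$ be generic and let $w\in D$ be a $p'$-degree, belonging to
the series of $s$. We bound $P/w$ from below. A factor $\GL_m(q^k)$
of $C(s)$, where we count $\SO_2^+$ as $\GL_1$, contributes at least
$q^{mk}(1-q^{-k})$. Any other factor of rank $a$ contributes at least
$q^a$, even after division by an odd unipotent degree of
$\Sp_{2a}(2)$. For each $k$ there are at most $(q^k-1)/k$ factors of
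the first kind. So if we list them by increasing $k$, the $i$th has
$q^k\geq i+1$, that is, $1-q^{-k}\geq i/(i+1)$. There are at most $n$
of them, and at most $n/2$ in the unitary case. In the linear case
the first satisfies $1-q^{-k}\geq(q-1)/q$, which offsets the division
by the scalars. It follows that $P/w$ is at least
\[
\frac{2q^{n-1}}{n+1},\qquad \frac{2q^n}{(q+1)(n+2)},\qquad \frac{q^n}{n+1}
\]
in the linear, unitary and remaining cases respectively. Each
$\ell_j$ is odd and congruent to $1$ modulo the order attached to it.
From this one checks, row by row, that the bound exceeds
$|T_j|/\ell_j$ for every $j$. Now choose $j$ with $\ell_j\mid v$, and
put $u=P/|T_j|$. A common multiple $w$ of $u$ and $v$ would have
$P/w\leq|T_j|/\ell_j$.
\end{proof}

\section{Nonabelian composition factors}\label{sec:socle}

In this section we prove Theorem~\ref{thm:socle}. Let $S^k$ be the
minimal normal subgroup of $X$, with $S$ simple. Every degree of
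$S^k$ divides a member of $D$, and hence divides $|H|$. We call
$\tau\in\Irr(S)$ \emph{extendible} if it is nonlinear and extends to
$\Aut(S)$. In that case $\tau(1)^k\in D$ by~\cite[Lemma~5]{BCLP}.
Also $\tau\times1\times\dots\times1$ extends to its inertia group,
which has index $k$ in $X$, so $k\tau(1)\in D$.

\medskip
\emph{Step 1: If $S$ has an extendible character $\tau$ of
$p'$-degree greater than $3$, then $k=1$.}

If $H$ is generic, then some $\ell=\ell_j$ divides $\tau(1)$, and
Lemma~\ref{lem:tori}(a) gives $(k\tau(1))_\ell=\tau(1)_\ell^k$. So
$k\geq5^{k-1}$ and $k=1$. In the other three groups no odd degree is
a proper power of an integer greater than $3$.

\medskip
\emph{Step 2: $S$ is of Lie type in characteristic $p$.}

Here the Tits group counts as sporadic, and $\Sp_4(2)'$, $G_2(2)'$
and ${}^2G_2(3)'$ count only as $\PSL_2(9)$, $\PSU_3(3)$ and
$\PSL_2(8)$. Suppose that the claim fails. If $S$ is of Lie type, its
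Steinberg character is extendible. Otherwise $S$ has two extendible
characters of coprime degrees~\cite[Theorems~3 and~4]{BCLP}. So $k=1$
by Step~1. The next two paragraphs follow arguments of~\cite{TV1}.

Let $S$ be of Lie type, with Steinberg degree $w\in D$. By~\cite{MZ},
either $H=\Sp_6(2)$ and $w\in\{7,27\}$, or $w$ is a Weil degree. In
the first case $S\neq\PSL_2(7)\cong\PSL_3(2)$ and $13\nmid|S|$. So
$S=\PSU_3(3)$, which gives $6\in D$, and this is false. In the second
case either $H=\PSL_n^\eps(q)$ with $n$ prime and
$w=(q^n-\eps)/(q-\eps)$, or $H=\PSp_{2n}(q)$ and $w=(q^n\pm1)/2$.
By~\cite{TZ} we then have $c(H)\geq w-1$, and the next degree after
$w$ exceeds $w^{7/5}$. If $S\neq\PSL_2(w)$, then $S$ has an
extendible character of degree less than $w-1$ by~\cite[\S5]{CN}. If
$S=\PSL_2(w)$, then $X$ has a degree between $w+1$ and
$(w+1)|\Out(S)|$. The latter number is less than $w^{7/5}$, as
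$w\geq11$ is a power of a prime at least $7$. Both cases are
impossible.

Let $S=\Al_m$ with $m\geq7$, so that $m-1\in D$. For $m\geq10$ we
have $b(\Al_m)\geq2^{m-1}$ (see~\cite[\S2]{TV1}), whence
$4^{c(H)}<|H|$. For $m\leq9$ we have $c(H)\leq8$. This leaves
$H=\Sp_6(2)$, $\PSU_5(2)$ or $\PSp_6(3)$. Then $77\nmid|H|$, so
$m\leq10$. Table~\ref{tab:small} now gives $m=8$ and $p=2$. But
$\Al_8\cong\PSL_4(2)$.

Let $S$ be sporadic; we use~\cite{Atlas}. If $S$ is $M_{11}$,
$M_{12}$, $M_{24}$, $Co_2$, $Co_3$ or $J_2$, then $X$ has a degree in
$\{16,23,32,36\}$, contrary to Table~\ref{tab:small}. If $S$ is
$M_{22}$, $M_{23}$, $HS$, $McL$ or the Tits group, then $X$ has the
degree $21$, $22$, $22$, $22$ or $27$, and $|H|$ is divisible by
$11$, $23$, $25$, $25$ or $13$ respectively. This again contradicts
the table. For the other groups we have $c(H)\leq c(X)\leq t$ and
$m\mid|H|$, with $t$ and $m$ as follows.
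\begin{center}\small
\begin{tabular}{lrl|lrl|lrl}
\hline
$S$&$t$&$m$&$S$&$t$&$m$&$S$&$t$&$m$\\ \hline
$J_1$&56&$19$&$HN$&266&$19$&$Ly$&2480&$67$\\
$Fi_{22}$&78&$11\cdot13$&$Co_1$&276&$23$&$B$&4371&$47$\\
$He$&102&$7^3$&$Ru$&378&$29$&$Fi_{24}'$&8671&$23\cdot29$\\
$Suz$&143&$7\cdot11\cdot13$&$Fi_{23}$&782&$23$&$O'N$&10944&$7^3\cdot11\cdot19\cdot31$\\
$J_3$, $Th$&248&$19$&$J_4$&1333&$23$&$M$&196883&$47\cdot59$\\ \hline
\end{tabular}
\end{center}
For the finitely many $H$ with $c(H)\leq t$, the orders of $q$ modulo
the prime divisors of $m$ show that $m\mid|H|$ in only two cases. One
is $S=Suz$ with $H=\PSp_{10}(3)$. The other is $S\in\{J_3,Th,HN\}$
with $H=\PSU_9(2)$ or $\PSp_6(7)$. The nontrivial degrees below $400$
of these three groups $H$ lie in $\{121,170,171\}$, while $X$ has one
of the degrees $143$, $324$, $248$, $133$, $266$. This completes
Step~2.

\medskip
Let $\rho$ and $\eta$ be the rank and the Coxeter number of the
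algebraic group underlying $S$. Define $Q=q^x$ by
$|S|_p=Q^{\rho\eta/2}$. The Steinberg character of $S$
and~\eqref{eq:St} give
\begin{equation}\label{eq:N}
kx\rho\eta=2N.
\end{equation}
Moreover $|S|^k$ divides $|H|$, since $S$ has characters of defect
zero for all primes~\cite{Wi}.

\medskip
\emph{Step 3: $k=1$. If $H$ has type $A$, then $x\eta=n$. Otherwise
$x\eta$ is an even integer with $g<x\eta\leq2n$, and $x\eta\leq2n-2$
in type $D_n^+$.}

The groups $G_2(3)$ and $F_4(2)$ have extendible characters of
degrees $14$ and $833$, so for them $k=1$ by Step~1. But
$14\notin D$. Also $q^N=2^{24}$ forces $H=\PSL_4^\pm(16)$ or
$\PO_8^\pm(4)$, where $c(H)>1000$. So these two groups do not occur.

Every other $S$ has a character $\xi$, extendible if $\rho\geq3$,
whose degree is not a power of $p$ and satisfies
\begin{equation}\label{eq:xi}
Q^{\eta-1}\leq|S|_p/\xi(1)_p<Q^\eta.
\end{equation}
For $\PSL_2(Q)$ take $\xi(1)=Q-1$. For $\Sp_{2\rho}(2)$ take the
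character corresponding to the Steinberg character of the centralizer
$3\times\Sp_{2\rho-2}(2)$. Otherwise take a unipotent character with
$a$-invariant $\rho\eta/2-\eta+1$; see~\cite[\S\S13.8--13.9]{Ca}
and~\cite[Theorems~2.4 and~2.5]{Ma2}. The degree $\xi(1)|S|_p^{k-1}$
divides a member of $D\setminus\{q^N\}$, so Lemma~\ref{lem:ppart}
gives $x\eta>g$.

Now $2|S|$ is divisible by $Q^\eta+1$ if $S$ is a Suzuki group, a Ree
group or a unitary group of odd dimension, and by $Q^\eta-1$
otherwise. Define $K$ by $p^K=Q^{2\eta}$ or $p^K=Q^\eta$ accordingly.

Assume first that $p^K\neq2^6$. Let $\ell$ be a prime modulo which
$p$ has order $K$, and let $i$ be the order of $q$ modulo $\ell$.
Then $\Phi_i$ divides the order polynomial of $H$, and $fi=cK$ for an
integer $c$ prime to $i$. We have $i<3g$, and $i\leq2g$ if $i$ is
odd. As $K>fg$, it follows that $c=1$ and $q^i=p^K$. If $H$ is
unitary, $q^i=Q^\eta$ and $i\equiv2\pmod4$, we replace $\ell$ by a
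prime modulo which $q$ has order $i/2$. This prime also divides
$|S|$, so $i\leq n$. The order formula for $H$ now gives the
assertions on $x\eta$. It also shows that the cyclotomic factor
divisible by $\ell$ occurs only once. Hence $|S|_\ell=|H|_\ell$ and
$k=1$.

If $p^K=2^6$, then $q=2$, $x\eta=6$ and $g\leq5$. Since $N=3k\rho$,
the group $H$ is $\PSL_6^\pm(2)$, $\Sp_6(2)$ or $\Omega_8^\pm(2)$. As
$7^k\mid|H|$ and $k\mid N$, we get $k=1$ again.

\medskip
\emph{Step 4: $S\cong H$.}

Let $H$ have type $A$. Then $\rho=n-1$ by~\eqref{eq:N}, and
$\xi(1)\in D$. The middle term of~\eqref{eq:xi} is a power of $q$
less than $q^n$, so $q^n/Q\leq q^{n-1}$ and $x\geq1$. Thus
$\eta\leq\rho+1$, which forces $S=\PSL_n^\pm(q)$. The sign is $\eps$
because $|S|$ divides $|H|$.

Now let $H$ have another type, and put $i=x\eta$. The argument of
Step~3 shows that $S$ is not a Suzuki, Ree or odd-dimensional unitary
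group. It also shows the following.
\begin{itemize}
\item[$(*)$] If $\Phi_j$ divides the order polynomial of $S$ and
$xj>n$, then $xj$ is an even integer and $xj\leq2n$.
\end{itemize}
(If $Q^j=2^6$, then $q=2$ and $xj=6$, so $(*)$ holds here too.) Since
$\rho i=2N$, we have $\rho\geq n$, unless $H=\PO_{2n}^-(q)$, $i=2n$
and $\rho=n-1$. In particular $\rho\geq3$. Moreover $i\geq n+2$. This
is clear if $g>n$, and if $g=n$ it holds because $n+1\nmid2n^2$.

If $S=\PSL^\pm_{\eta}(Q)$, then $(*)$ with $j=\eta-1$ or $j=2\eta-2$
gives $x\geq2$. So $N\geq\rho(\rho+1)$. This leaves only
$H=\PO_{2n}^-(q)$ and $S=\PSL_n^\pm(q^2)$, where $|S|>|H|$. The group
${}^3D_4(Q)$ is excluded by $j=12$.

Let $S$ have type $F_4$, $E_6$, ${}^2E_6$, $E_7$ or $E_8$. Then
$\rho\leq n$. Indeed, either $i\geq h$, or else $g=n$ and $\rho$ is a
divisor of $n^2$ less than $2n$. So $n\in\{\rho,\rho+1\}$ and
$i\in\{2\rho-2,2\rho,2\rho+2\}$. Taking $j=8,9,18,14,24$
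respectively, we contradict $(*)$ unless $S=F_4(Q)$ and
$H=\PO_8^\pm(Q^2)$. In that case $|S|_\ell=|H|_\ell^2$ for a prime
$\ell$ modulo which $Q$ has order $3$, which is impossible.

So $S$ is symplectic or orthogonal, and $(*)$ with $j=\eta-2$ gives
$x\geq1$. If $x>1$, then~\eqref{eq:N} forces $i=2n$, $n\geq4$, and
$x=n/(n-1)$ or $x=n/(n-2)$, the latter only for $n\geq5$. Then
$2n-4<xj<2n-2$, contrary to $(*)$. Hence $x=1$, and $S$ and $H$ have
the same Weyl group. In type $D_n$ their signs agree, as $|S|$
divides $|H|$. Finally, for odd $q$ the groups $\PSp_{2n}(q)$ and
$\Omega_{2n+1}(q)$ have characters of degrees
\[
q^{N-n}(q^n\pm1)/2\qquad\text{and}\qquad q^{N-2n+2}(q^{2n}-1)/(q^2-1)
\]
respectively, for a suitable sign. By Lemma~\ref{lem:ppart}, neither
divides a degree of the other group.

\medskip
\emph{Step 5: $X\leq\ID(H)$.}

The groups $\Sp_6(2)$ and $\Sp_8(2)$ have no outer automorphisms. For
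$\Omega_8^+(2)$, the group $\Out(H)$ permutes the three characters of
degree $35$ faithfully, and $70,105\notin D$. So let $H$ be generic,
and suppose that $\sigma\in X\setminus\ID(H)$. It permutes the
Lusztig series through a dual automorphism $\sigma^*$ of $L^*$. It
suffices to find $s\in T_1\cap H^*$, of order divisible by $\ell_1$,
whose class is moved by $\sigma^*$. For then the corresponding
character of degree $u=P/|T_1|$ is not $X$-invariant, contrary to
Lemma~\ref{lem:tori}(c).

Modulo inner automorphisms of $L^*$, write $\sigma^*=\varphi^a\beta$.
Here $\varphi$ is the standard field automorphism, which raises
eigenvalues to the $p$th power, and $\beta$ is a graph automorphism.
We have $0\leq a<f$ for untwisted $H$, while $0\leq a<2f$ and
$\beta=1$ for twisted $H$.

If $H=\PSL_n(q)$, let $n_0$ be the odd member of $\{n-1,n\}$, and let
$s$ generate $T_1\cap H^*$. Its order divides $q^{n_0}-1$ and exceeds
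$q^{n_0/2}+1$, so it does not divide $p^j\pm1$ for $0<j<fn_0$. Thus
$s^{\pm p^a}$ is conjugate to $s$ only if $a=0$ and the sign is $+$.

If $H$ is not linear and $a\neq0$, take $s$ of order $\ell_1$. Its
class is fixed by $\beta$: in type $D_n^+$ it has the eigenvalue $1$,
and for $n=4$ it is conjugate into $G_2(q)$. A power $s^j$ is
conjugate to $s$ only if $j$ is congruent modulo $\ell_1$ to a power
of $q$, or of $q^2$ for twisted $H$. By the choice of $\ell_1$, this
fails for $j=p^a$.

There remains $H=\PO_{2n}^+(q)$ with $\sigma^*=\beta$. Let
$s=(t,t')\in\SO_{2n-2}^-(q)\times\SO_2^-(q)$, where $t$ and $t'$ are
irreducible of orders $q^{n-1}+1$ and $q+1$. Then $s$ has trivial
spinor norm, has no eigenvalue $\pm1$, and is not conjugate to $-s$.
So its class is moved by the standard graph involution. For $n=4$ the
other graph involutions are conjugate to this one. To handle
triality, let $\lambda$ be an eigenvalue of $t$, and give $t'$ the
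eigenvalue $\lambda^{1-q+q^2}$. A lift of $s$ to the spin group then
has an eigenvalue $\pm1$ on a half-spin module but not on the natural
module, so triality moves the class. This proves
Theorem~\ref{thm:socle}. \qed

\section{Abelian normal subgroups}\label{sec:abelian}

We prove Theorem~\ref{thm:abelian}, starting with an elementary orbit
count.

\begin{lemma}\label{lem:orbits}
An abelian $p'$-group $T$ acting faithfully on an abelian $p$-group
$V$ has at most $|V||T|^{-1/2}$ orbits.
\end{lemma}

\begin{proof}
Let $\omega(T,V)$ be the average of $|V:\bC_V(t)|^{-1}$ over $T$. We
must show that $\omega(T,V)\leq|T|^{-1/2}$. By coprimeness we may
replace $V$ by the sum of its composition factors. If $T\neq1$, write
$V=V_1\oplus V_2$, where $V_1$ is irreducible with kernel $T_0$ of
index $m>1$. Then $T_0$ is faithful on $V_2$, the elements outside
$T_0$ fix only $0$ in $V_1$, and $|V_1|\geq m+1$. The average of
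$|V_2:\bC_{V_2}(t)|^{-1}$ over a coset of $T_0$ is at most
$\omega(T_0,V_2)$, because it counts only the $T_0$-orbits fixed by
that coset. Hence
\[
\omega(T,V)\leq\frac1m\Big(1+\frac{m-1}{m+1}\Big)\omega(T_0,V_2)
=\frac{2}{m+1}\,\omega(T_0,V_2)\leq m^{-1/2}\omega(T_0,V_2),
\]
and induction applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
Passing to a quotient, we may assume that $V$ is an $\ell$-group for
a prime $\ell$. The simple group $H$ acts faithfully on $V$.

\medskip
1) \emph{The case $\ell=p$.} For $y\in X$ put
$\Psi(y)=\St(yV)|\bC_V(y)|$ if $y$ is $p$-regular, and $\Psi(y)=0$
otherwise. A $p$-regular $z\in H$ has exactly $|V:\bC_V(z)|$
preimages that are $p$-regular. So $\Psi$ has the same inner products
with the irreducible $p$-Brauer characters of $X$, which are those of
$H$, as $\St$ has in $H$. Since $\St$ has defect zero, $\Psi$ is the
character of the projective cover of $\St$ for $X$. In particular,
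$\Psi$ is a character. Writing $\Psi=\sum m_\chi\chi$, we get
\[
|V|q^N=\Psi(1)\leq b(X)\sum m_\chi^2=b(X)[\Psi,\Psi]=b(X)[\St^2,\pi]_H,
\]
where $\pi$ is the permutation character of $H$ on $V$.

Let $W$ be the Weyl group, and for $w\in W$ let $T_w$ be the image in
$H$ of a maximal torus of $L$ of type $w$.
By~\cite[7.5.4 and 7.6.6]{Ca},
\[
\St^2=\frac1{|W|}\sum_{w\in W}(1_{T_w})^H.
\]
Taking degrees, we see that the average of $|T_w|^{-1}$ is
$q^{2N}/|H|$. By Frobenius reciprocity, Lemma~\ref{lem:orbits} and
the Cauchy--Schwarz inequality,
\[
[\St^2,\pi]_H\leq\frac{|V|}{|W|}\sum_w|T_w|^{-1/2}\leq\frac{|V|q^N}{|H|^{1/2}}.
\]
Therefore $b(X)^2\geq|H|>b(H)^2$.

\medskip
2) \emph{The case $\ell\neq p$.} Here we use a count familiar from
the $k(GV)$ problem. Let $U=\Irr(V)$, and let $\mu$ be the minimum of
$|U:\bC_U(y)|$ over $1\neq y\in H$. At most $k(H_\lambda)$
irreducible characters of $X$ lie over $\lambda\in U$, so
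\[
k(X)\leq\frac1{|H|}\sum_{\lambda\in U}|H_\lambda|k(H_\lambda)
=\frac1{|H|}\sum_{\substack{y,z\in H\\ yz=zy}}|\bC_U(\langle y,z\rangle)|
\leq|V|\Big(\frac1{|H|}+\frac{k(H)}{\mu}\Big).
\]
Suppose that $b(X)\leq b(H)$. Since $|X|\leq k(X)b(X)^2$, we obtain
\begin{equation}\label{eq:count}
\frac{|H|}{b(H)^2}\leq\frac1{|H|}+\frac{k(H)}{\mu}.
\end{equation}
The left side exceeds $1+1/|H|$, so $\mu<k(H)$.

Some composition factor of $U$ is nontrivial. Let it have dimension
$m$ over its endomorphism field $F$. Let $\alpha$ be the dimension of
the natural module of $H$, increased by $1$ if $H$ is symplectic and
$q$ is even. By~\cite{GS}, $H$ is generated by $\alpha$ conjugates of
any element of prime order, and the increase is needed only for
transvections. Hence $\mu\geq|F|^{\lceil m/\alpha\rceil}$, where
$|F|\geq3$ if $p=2$. Also $k(H)\leq15.2q^r$
by~\cite[Corollary~1.2]{FG}.

If $H$ is not in Table~\ref{tab:small}, the Landazuri--Seitz
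bounds~\cite[Theorem~5.3.9]{KL} show that $m$ is at least
\[
q^{n-1}-1,\quad \frac{q^n-q}{q+1},\quad \frac{q^n-1}2,\quad
\frac{q^{n-1}(q^{n-1}-1)(q-1)}2,\quad q^{n-1}(q^{n-1}-1),\quad q^{n-2}(q^{n-1}-1)
\]
for the linear groups, the unitary groups, the symplectic groups with
$q$ odd and with $q$ even, and the orthogonal groups of odd and of
even dimension, respectively. These give $\mu\geq15.2q^r$, a
contradiction. The entries of Table~\ref{tab:small} give
$\mu\geq k(H)$ except for four groups.

For $\PSp_6(3)$ and $\PSp_8(3)$ only $\ell=2$ remains. By~\cite{HiM},
the modules of dimensions $13$ and $40$ have $F=\FF_4$, and the other
nontrivial ones have dimension at least $78$ and more than $250$
respectively. So $\mu\geq64$ and $\mu\geq1024$, which settles
$\PSp_8(3)$. For $\PSU_5(2)$ we have $\mu\geq9$. The same holds for
$\Sp_6(2)$, since a transvection acts as an involution of determinant
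$1$. So for $\PSp_6(3)$, $\PSU_5(2)$ and $\Sp_6(2)$ the ratio
$k(H)/\mu$ is at most $74/64$, $47/9$ and $30/9$. On the other hand,
$|H|/b(H)^2$ exceeds $2$, $9$ and $5$ by~\cite{Atlas}. This
contradicts~\eqref{eq:count}.
\end{proof}

\section{Diagonal automorphisms and covering groups}\label{sec:diag}

In this section we prove Theorem~\ref{thm:diag}. We may assume that
$d>1$. Put $E=G'$ and $A=G/E\bZ(G)$. Every $p'$-degree of $G$ has the
form $jP/(e(t)\gamma(t))$ with $t\in L^*$ and $j$ dividing $|A|$.
Here $j$ is a multiple of the length of the $A$-orbit of a semisimple
character for $t$, and equals that length if $A$ is cyclic. If $A=1$,
then $\cd(G)=\cd(E)$.

We regard $\gamma(s)$ as a polynomial in $q$. Its degree is
$r+\nu(s)$, where $\nu(s)$ is the number of positive roots of $C(s)$.

\begin{lemma}\label{lem:rigid}
If $\gamma(t)/\gamma(s)$ involves only primes dividing $q^2-1$, then
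each $\Phi_i$ with $i\geq3$ has the same multiplicity in $\gamma(t)$
and in $\gamma(s)$, except possibly $\Phi_6$ when $q=2$.
\end{lemma}

\begin{proof}
Otherwise take the largest offending $i$ and a prime $\ell$ modulo
which $q$ has order $i$. This prime divides $\Phi_j(q)$ only for
$j=i\ell^a$, so it occurs in the quotient.
\end{proof}

\subsection*{Symplectic and orthogonal groups}

Here $q$ is odd. By~\cite[Theorem~5.2]{TZ}, the only nonlinear
irreducible characters of $\Sp_{2n}(q)$ of degree at most $(q^n+1)/2$
are the Weil characters. There are two of each degree $(q^n\pm1)/2$,
the diagonal automorphism interchanges them, and exactly one pair is
faithful. This proves the theorem for symplectic groups. For
orthogonal groups we need the following.

\begin{proposition}\label{prop:orth}
Let $H$ be orthogonal and $q$ odd.

\textup{(a)} Each coset of order $2$ in $L^*/H^*$ contains a
semisimple $s$ such that $e(t)\gamma(t)$ is neither $e(s)\gamma(s)$
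nor $2e(s)\gamma(s)$, for every semisimple $t\in H^*$.

\textup{(b)} There is a semisimple $s\in H^*$ with $e(s)=d$ such that
no semisimple $t\in L^*$ has $\gamma(t)=2^a\gamma(s)$ with $a\geq1$.
\end{proposition}

By (a), if $\bZ(E)\neq1$ then $E$ has a degree outside $D$. Now let
$A\neq1$, and suppose that the degree $P/(d\gamma(s))$ from (b) is a
degree of $G$. Then $\gamma(t)/\gamma(s)=jd/e(t)$ for some $t$. This
is a power of $2$, and it is not $1$, since $e(t)=d$ implies $j=|A|$.
So the proposition gives Theorem~\ref{thm:diag} for orthogonal
groups.

\begin{proof}
Say that $t$ \emph{matches} $s$ if $\gamma(t)=2^a\gamma(s)$ with
$a\geq-1$. Only such $t$ need to be considered. By
Lemma~\ref{lem:rigid} we then have $2^a=(q-1)^i(q+1)^j$ with
$i+j=\nu(t)-\nu(s)$. If $q>3$, this forces $i+j\geq0$. If $q=3$ and
$\Phi_2^{n-2}$ divides $\gamma(s)$, then $j\leq2$ and $i+j=a-j$. In
both cases
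\begin{equation}\label{eq:nu}
\nu(t)\geq\nu(s)+\min(0,a-2).
\end{equation}
We use four kinds of elements.

\smallskip
1) Let $H$ have type $B_n$, or type $D_n^+$ with $n\geq6$ even. For
$\delta=\pm$ there is a similitude $s$ with multiplier $\mu$ such
that $s^2=-\mu$, $C(s)=\GL_n^\delta(q)$ and $e(s)=2$. Here $-\mu$ is
a square exactly when $\delta=+$. Let $t$ match $s$, and let $n_0$
and $n_1$ be the odd and the even member of $\{n-1,n\}$.

Some factor of $C(t)$ involves $\Phi_{n_0}(\delta q)$ but not
$\Phi_{n_0}(-\delta q)$, and so has rank at least $n_0$. It is not an
orthogonal group, since $\Phi_{2n-4}$ does not divide $\gamma(s)$ in
type $D_n^+$. So it is $\GL_m^\delta(q^k)$ with $k\mid n_0$. If
$n\geq4$, it must also involve $\Phi_{n_1}(\delta q)$, whence $k=1$
and $m=n$. If $n=3$, the same follows from
$\gamma(t)\geq\gamma(s)/2$. Thus $\gamma(t)=\gamma(s)$ and
$e(t)\leq2$. If $e(t)=2$, then the two eigenvalues of $t$ are
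opposite, and its multiplier lies in the square class of $\mu$.

For exactly one $\delta$ the multiplier is a square. This proves the
proposition in type $B_n$. In type $D_n^+$ it proves (a) for the two
cosets with nonsquare multiplier, which are interchanged by the graph
automorphism.

\smallskip
2) From now on $H$ has type $D_n^\eps$. Let $s$ act as $-1$ on a
plane of type $\delta$ and trivially on its orthogonal complement.
Then $C(s)=\SO_2^\delta(q)\times\SO_{2n-2}^{\eps\delta}(q)$ and
$e(s)=2$. Let $t$ match $s$; clearly $t\neq1$. We claim that $C(t)$
has type $D_{n-1}$, up to triality for $D_4^+$.

Any other proper centralizer has at most
$\max\{n(n-1)/2,\ (n-2)(n-3)+2\}$ positive roots. For $n\geq5$ this
contradicts~\eqref{eq:nu}, except for type $A_4$ in $D_5$, which is
excluded because it involves $\Phi_5$ or $\Phi_{10}$. For $n=4$, a
single factor must involve $\Phi_4$ and exactly one of $\Phi_3$ and
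$\Phi_6$, so it has type $A_3$. This proves the claim. The
multiplicity of $\Phi_{2n-2}$ now shows that the signs agree. Thus
$\gamma(t)=\gamma(s)$, and either $e(t)=1$ or $t$ is conjugate to $s$
(up to triality).

If $d=2$, then $s\in H^*$ and (b) follows. If $d=4$, we choose
$\delta$ so that $s$ has nontrivial spinor norm. This proves (a) for
the nontrivial coset with square multiplier. That is the only coset
of order $2$ when $n$ is odd, and for $n=4$ the other two are its
images under triality. It remains to prove (a) for $d=2$ and (b) for
$d=4$. Put $m=\lfloor n/2\rfloor$.

\smallskip
3) Let $d=2$, so that $\eps=-$ if $n$ is even. There is an $s$ with
nonsquare multiplier for which $C(s)$ is $\SO_{2m}^-(q^2)$, times a
torus of rank one if $n$ is odd. If $t$ matches $s$, then a factor of
$C(t)$ involves $\Phi_{4m}$. It has rank at least $n-1$, so it also
involves $\Phi_{4m-4}$. No group $\GL_c^\pm(q^k)$ of rank at most $n$
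involves both. The factor is not orthogonal over $\FF_q$, as it does
not involve $\Phi_{4m-2}$. So it is orthogonal over $\FF_{q^2}$.
Hence $t$ has nonsquare multiplier, and $t\notin H^*$.

\smallskip
4) Let $d=4$. Let $s$ have $1$- and $(-1)$-eigenspaces of dimension
$2m$ and type $\delta$. For odd $n$, let $s$ have order $4$ on the
remaining plane; this is possible since $4\mid q-\eps$. We choose
$\delta$ so that $s$ has trivial spinor norm. Then $e(s)=4$ and
$\gamma(s)=y^2(q-\eps)^{n-2m}$, where $y$ is the $p'$-part of
$|\SO_{2m}^\delta(q)|$. Suppose that $\gamma(t)=2^a\gamma(s)$ with
$a\geq1$. We show that $\gamma(t)\leq y^2(q+1)^{n-2m}$. This number
is less than $2\gamma(s)$, which is the desired contradiction.

Let $m=2$. If $\delta=+$, then $C(t)$ has at most four simple
components, all of type $A_1$ over $\FF_q$, and involves only
$\Phi_1$ and $\Phi_2$. If $\delta=-$, then the factors involving
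$\Phi_4$ have total rank $4$ and contribute at most $(q^4-1)^2$. The
bound follows in both cases.

Let $m=3$. Two factors of $C(t)$ involve $\Phi_3(\delta q)$. They
have total rank at least $6$, and $\Phi_4^2$ divides $\gamma(t)$. So
each of them is $\SO_6^\delta(q)$ or $\GL_4^\delta(q)$, and the bound
follows.

Let $m\geq4$. If $\Phi_i$ divides $y$, then $i\leq2m$, and $i\leq m$
for odd $i$. If $\Phi_{2m}$ divides $y$, then $i<m$ for odd $i$.
Consequently the orthogonal factors of $C(t)$ over $\FF_q$ have ranks
$b,c\leq m$ (possibly $0$). Likewise a factor $\GL_\rho^\pm(q)$ has
$\rho\leq m+1$, and a factor $\SO_{2j}^\pm(q^2)$ has $4j-4\leq2m$. So
apart from the orthogonal factors over $\FF_q$, a factor of rank
$\rho$ has at most $\rho m/2$ positive roots. Thus
\[
\nu(t)\leq b(b-1)+c(c-1)+(2m+1-b-c)m/2.
\]
The right side is convex in $b$ and in $c$. Unless $b=c=m$, it is at
most
\[
\nu(s)+m/2-\min\{m(m-2)/2,\ 3m/2-2\}<\nu(s)-1,
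\]
contrary to~\eqref{eq:nu}. So $b=c=m$. The multiplicity of
$\Phi_{2m}$ shows that both signs are $\delta$, and the bound
follows.
\end{proof}

\subsection*{Linear and unitary groups}

Let $K$ be the group of scalars in $\GL_n^\eps(q)$, of order
$\kappa=q-\eps$. A semisimple $s\in\GL_n^\eps(q)$ maps into $H^*$ if
and only if $\det s\in K^d$, and $e(s)$ is the number of $z\in K$
with $zs$ conjugate to $s$. To each orbit of
$\lambda\mapsto\lambda^{\eps q}$ on the eigenvalues, of length $k$
and multiplicity $m$, we attach the \emph{chain}
$\{k,2k,\dots,mk\}$. The tops of the chains add up to $n$, and
\[
\kappa\gamma(s)=\prod|(\eps q)^j-1|,
\]
where $j$ runs over the entries of all the chains. The number of
entries is the multiplicity of $q-\eps$ in this polynomial. Under the
hypothesis of Lemma~\ref{lem:rigid}, each $j\geq3$ (each $j\geq4$ if
$q=2$) occurs equally often as an entry for $s$ and for $t$. We also
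note that
\begin{equation}\label{eq:indep}
\text{if $q\geq4$ and $(q-\eps)^i(q+\eps)^j$ is an integer dividing $\kappa$, then $j=0$.}
\end{equation}
This is clear if $q+\eps$ has an odd prime divisor. Otherwise
$q+\eps\geq4$ is a power of $2$ and $\kappa/2>1$ is odd. Then
$i\in\{0,1\}$, and the $2$-parts give $j=0$.

\begin{proof}[Proof of Theorem~\ref{thm:diag}\textup{(a)} in type $A$]
Suppose that $\bZ(E)\neq1$. Choose $z\in K$, of prime order modulo
$K^d$, such that elements of determinant $z$ label characters of $E$.
We find an $s$ of determinant $z$ whose semisimple degree is not in
$D$. In each case we let $t$ satisfy $e(t)\gamma(t)=e(s)\gamma(s)$
and show that $\det t\notin K^d$.

Let $d=\kappa$, and take $s=\mathrm{diag}(z,1,\dots,1)$. Then $t$ has
two chains, with tops $n-1$ and $1$. So $e(t)=1=e(s)$ and
$\gamma(t)=\gamma(s)$. Hence $t=\mathrm{diag}(a,b,\dots,b)$ with
$a\neq b$, and $\det t=a/b\notin K^d=1$. Since $e(s)=1$, the
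character for $s$ extends to $G$ for every $A$. So when $d=\kappa$,
we get $E\cong H$ without assuming that $A=1$.

Let $d<\kappa$ and $q=3$. Then $\eps=-$, $d=2$, $n\equiv2\pmod4$, and
$z$ has order $4$. Take $s$ with characteristic polynomial
$(x^2\pm z)^{n/2}$, for a suitable sign. It has the single chain
$\{2,4,\dots,n\}$, and hence so has $t$. Thus $e(t)=2$, the
eigenvalues of $t$ are $\pm\lambda$ with $\lambda^4=-1$, and $\det t$
has order $4$.

Finally let $d<\kappa$ and $q\geq4$. Put $\omega=(-1)^{(d-1)n/d}$,
and take $s$ with characteristic polynomial
$(x^d-\omega z)(x^d-1)^{n/d-1}$. Then $e(s)=d$ and
$\gamma(t)/\gamma(s)=d/e(t)$. By~\eqref{eq:indep}, $e(t)=d$, and $t$
has as many entries as $s$. Group the eigenvalues $\lambda$ of $t$
according to the orbit of $\lambda^d$. Suppose that the $i$th group
has multiplicity $m_i$, that its orbit has length $k_i$ and product
$y_i\in K$, and that $y_i$ has order $o_i$ modulo $K^d$. The group
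then consists of $d/o_i$ orbits of length $k_io_i$. So
\[
\det t=\omega\prod y_i^{m_i},\qquad
n-(\text{number of entries})=d\sum m_i(k_i-1/o_i).
\]
For $s$ the last sum is $1-1/o$, where $o$ is the order of $\omega z$
modulo $K^d$. Each nonzero term of the sum is at least $1/2$. So for
$t$ there is at most one nonzero term, and it has $m_i=k_i=1$ and
$o_i=o$. Thus $\omega\det t$ has order $o$ modulo $K^d$. As $o$
differs from the order of $\omega$ modulo $K^d$, we get
$\det t\notin K^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diag}\textup{(b)} in type $A$]
Let $e$ be any divisor of $d$ that does not divide $d/|A|$, for
instance $e=d$, and put $m=n/e$. Let $s$ have characteristic
polynomial $(x^e-1)^m$ if $e$ is odd or $m$ is even, and $(x^e+1)^m$
otherwise. Then $\det s=1$ and $e(s)=e$. There are $e/k$ chains, all
equal to $\{k,\dots,mk\}$, where $k\leq2$, and $k=2$ can occur only
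for the second polynomial.

Since $P/(e\gamma(s))\in\cd(G)$ and $A$ is cyclic, there is a $t$
with
\[
e'\gamma(t)=e\gamma(s),\qquad e'=\gcd(e(t),d/|A|).
\]
As $e\nmid e'$, we see that $\gamma(t)$ does not divide $\gamma(s)$.
We claim that $m=1$.

Suppose that $m\geq3$, and that $m\geq4$ if $q=2$. Then $mk$ is the
largest entry for $t$, and it occurs $e/k$ times. So $t$ has exactly
$e/k$ chains, each with top $mk$. If $k=2$, they have no odd entry
larger than $1$. Hence each is contained in $\{k,\dots,mk\}$, and
$\gamma(t)\mid\gamma(s)$, a contradiction. If $m=2$ and $q>2$, then
all entries for $t$ are $1$ or $2$. So $\kappa\gamma(t)$ divides
$(q-\eps)^n(q+\eps)^{n/2}=\kappa\gamma(s)$, again a contradiction.

Let $q=2$ and $m\in\{2,3\}$. Then $e=d=\kappa=3$,
$\gamma(t)=3\gamma(s)$, and all entries for $t$ are at most $3$. The
entries $1,2,3$ contribute $3,3,9$ to $\kappa\gamma(t)$. For $n=9$
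the largest possible product is $3^{12}=\kappa\gamma(s)$. For $n=6$
we need the product $3^7$. This forces $t$ to have the three elements
of $K$ as eigenvalues, with multiplicities $3,2,1$. Then
$\det t\neq1$, although we have seen that $E\cong H$. The claim is
proved.

Thus $n=d=e$, and every proper divisor of $n$ divides $n/|A|$. If
$q=3$, then $H=\PSU_4(3)$, and the four characters for $s$ are its
only characters of degree $280$~\cite{Atlas}. As $E\cong H$, we would
have $280\notin\cd(G)$. So $q\geq4$. Now
$\gamma(t)/\gamma(s)=n/e'>1$, and~\eqref{eq:indep} shows that
$n=\kappa$ and that $t$ has one more entry than $s$. Hence $s$ has
fewer than $n$ entries, so $k=2$ and $n$ is even. It follows that
$|A|=2$ and that $n$ is a power of $2$. Finally, $E\cong H$ because
$d=\kappa$.
\end{proof}

\section{Character codegrees - Theorem~C}\label{sec:C}

We use the theorem of Hung and Moret\'o~\cite{HM1} that two
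nonabelian simple groups $S$ and $H$ with $\cod(S)\subseteq\cod(H)$
are isomorphic. The reduction to small modules below
follows~\cite{HM2,TV3}. The new point is that the natural modules can
be excluded without knowing their second cohomology.

\begin{proof}[Proof of Theorem~C]
By the known cases, we may assume that $H$ is $\PSp_4(q)$ with
$q\geq3$, or is a unitary, symplectic or orthogonal group in
$\mathcal C$. No codegree of $H$ is prime, so $G$ is perfect, and
every simple quotient of $G$ is isomorphic to $H$. Suppose that
$G\not\cong H$. After passing to a quotient, we have
$\cod(G)\subseteq\cod(H)$ and $G/V\cong H$ for a minimal normal
subgroup $V$.

Suppose that $V$ is nonabelian. If $\bC_G(V)\neq1$, then
$G\cong H\times H$, and a faithful character has codegree larger than
$|H|$. Otherwise some nonlinear character of $V$ extends to
$G$~\cite{BCLP}. The extension is faithful, and its codegree again
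exceeds $|H|$. So $V$ is abelian. Every $\chi\in\Irr(G)$ that is
nontrivial on $V$ is faithful, and therefore
\begin{equation}\label{eq:cod}
\chi(1)/|V|\in\cd(H)\setminus\{1\}.
\end{equation}

Suppose that $V$ is central. If $|V|=p$, the degrees
in~\eqref{eq:covers} contradict~\eqref{eq:cod}. Otherwise $G$ is a
quotient of $L$. For unitary and symplectic $H$, a faithful Weil
character has $\chi(1)/|V|<c(H)$ by~\cite{TZ}. For orthogonal $H$,
Proposition~\ref{prop:orth}(a) gives a contradiction.

So $V$ is a nontrivial irreducible $H$-module. The squares of the
degrees of the faithful characters add up to $|H|(|V|-1)$, so $|V|^2$
divides $|H|$. For $\PSp_4(q)$ this is impossible, because
$|V|\geq q^4$ in characteristic $p$, and $V$ has dimension at least
$(q^2-1)/2$ otherwise~\cite[\S\S5.3--5.4]{KL}. For $H\in\mathcal C$,
the dimension bounds in Section~\ref{sec:abelian} show that $V$ is a
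$p$-group, and then $|V|\leq q^{N/2}$.
By~\cite[Propositions~5.4.6 and~5.4.11]{KL}, both $V$ and $\Irr(V)$
are the natural module, up to an automorphism of $H$. Its dimension
is at least $9$, $10$ or $8$ in the unitary, orthogonal or symplectic
case, and $q$ is even in the symplectic case.

In the unitary and orthogonal cases, let $\lambda\in\Irr(V)$ be a
nonsingular vector. Its stabilizer $J$ in $H$ is $\SU_m(q)$ with
$m\geq8$, or a group $\Omega_m(q)$ of some type with $m\geq9$. The
Schur multiplier of $J$ has order prime to $p$, so $\lambda$ extends
to its inertia group. Inducing the extension, we get a faithful
character of degree $|H:J|<|V|$, contrary to~\eqref{eq:cod}.

In the symplectic case let $\lambda\neq1$, with inertia group $I$.
Then $J=I/V$ has odd index in $H$, and $J=R\rtimes\Sp_{2n-2}(q)$ with
$|R|=q^{2n-1}$. By~\eqref{eq:cod}, every irreducible character of $I$
over $\lambda$ has degree divisible by $q^{2n}$. If
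$(n,q)\neq(4,2)$, then $\Sp_{2n-2}(q)$ has trivial multiplier, so
$\lambda$ extends to its preimage. Inducing the extension to $I$
gives a character of degree $q^{2n-1}$, a contradiction.

Finally, for $\Sp_8(2)$ the group $J$ is perfect with center of order
$2$. So the preimage of $\bZ(J)$ is central in $I/\ker\lambda$. The
squares of the degrees of the irreducible characters of $I$ over an
extension of $\lambda$ to this preimage add up to $|J|/2$. But
$|J|/2$ is not divisible by $|V|^2=2^{16}$. This contradiction
completes the proof.
\end{proof}

\section{Examples}\label{sec:examples}

We verify that the groups $G$ in Theorem~B(ii) have $\cd(G)=D$, using
the notation of Section~\ref{sec:diag}. Here $n=d=\kappa$ is a power
of $2$, and $H\times\bZ(G)$ has index $2$ in $G$.

Let $D_0$ be the set of degrees of the $G$-invariant irreducible
characters of $H$. The group $\ID(H)/H$ is cyclic of order $n$, so a
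character in the series of $s$ is $G$-invariant unless $e(s)=n$.
Together with $\det s=1$, this condition forces the characteristic
polynomial of $s$ to be $x^n+1$. This element has $n/2$ chains
$\{2\}$, and its series consists of $n$ characters of degree
\[
v=P/(q^2-1)^{n/2}.
\]
So $D=D_0\cup\{v\}$ and $\cd(G)=D_0\cup\{2v\}$. We show that $D_0$
contains both $v$ and $2v$.

Let $\lambda\in\FF_{q^2}^\times$ have order $q+\eps$. Then
$\lambda^{\eps q}=\lambda^{-1}$. Since $q\geq5$, the order of
$\lambda^2$ is odd and larger than $1$, so $\lambda^2\notin K$. Let
$s'$ have the $n$ eigenvalues $\lambda^{\pm1}z$ with $z\in K^2$. Then
$\det s'=1$, $e(s')=n/2$, and there are $n/2$ chains $\{2\}$. Hence
$2v\in D_0$. Now replace the two eigenvalues $\lambda^{\pm1}$ of $s'$
by $1,1$. The resulting element $t$ has $\det t=1$ and $e(t)=1$. It
has one chain $\{1,2\}$ and $n/2-1$ chains $\{2\}$. So
$\gamma(t)=(q^2-1)^{n/2}$, and $v\in D_0$. The smallest case is
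$H=\PSL_4(5)$, where $v=3224$.

These groups also show that diagonal automorphisms have to be allowed
in Theorem~A. The hypothesis that $G$ is nonsolvable is needed as
well, since for every $v>1$ there is a solvable Frobenius group with
degree set $\{1,v\}$.

\end{document}
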